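\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\op}{\operatorname}
\newcommand{\Lsp}{\operatorname{Lsp}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{Elimination of wave trace singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Poisson relation between the wave trace and the length spectrum is a strict inclusion for some smooth metric on every closed manifold of dimension at least two. In dimension at least three, all the nonzero singularities of the wave trace up to a given time can be removed, or prescribed at will, by a $C^0$-small change of the metric.
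\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to show that the wave trace of a closed Riemannian manifold need not be singular at the lengths of its closed geodesics. Let $(M,g)$ be closed, connected, smooth and of dimension $d\geq2$. Let $\lambda_j^2$, $\lambda_j\geq 0$, be the eigenvalues of the Laplacian $\Delta$ on functions, and let $\Lsp(g)$ be the set of lengths of closed geodesics. The wave trace $w_g(t)=\sum_j e^{-it\lambda_j}$ satisfies the {\em Poisson relation}
\begin{equation}\label{eqn: Poisson}
\op{sing\,supp} w_g\subset \{0\}\cup\pm\Lsp(g).
\end{equation}
If the closed geodesics of length $\ell$ are nondegenerate, the singularity at $\ell$ is described by complex numbers $a_0(g,\ell),a_1(g,\ell),\dots$, called the {\em wave invariants}. They all vanish if and only if $w_g$ is $C^\infty$ near $\ell$; see Section~\ref{section: wave invariants}.

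\begin{thm}\label{main thm}
Suppose $d\geq3$. Let $T,\varepsilon>0$, let $E\subset(0,T]$ be a finite set, and let $c_k(\ell)$, for $k\geq0$ and $\ell\in E$, be arbitrary complex numbers. There is a smooth metric $g'$ on $M$ such that:
\begin{enumerate}
\item $\|g'-g\|_{C^0}<\varepsilon$, and the closed geodesics of $g'$ of length $\leq T$ are nondegenerate;
\item $w_{g'}$ is $C^\infty$ near every point of $(0,T]\setminus E$;
\item $E\subset\Lsp(g')$, and $a_k(g',\ell)=c_k(\ell)$ for all $k\geq0$ and $\ell\in E$.
\end{enumerate}
If the closed geodesics of $g$ of length $\leq 2T$ are nondegenerate, we may also require that $g'=g$ outside a given nonempty open set, and near each closed geodesic of $g$ of length $\leq T$.
\end{thm}

When all the $c_k(\ell)$ are zero, $g'$ has closed geodesics of any finitely many chosen lengths, and yet
$$\op{sing\,supp}w_{g'}\cap[-T,T]=\{0\}.$$
For surfaces we prove less, but enough to make \eqref{eqn: Poisson} strict.

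\begin{thm}\label{thm: surfaces}
For every $\ell>0$, every closed surface has a smooth metric $g$ such that $\ell\in\Lsp(g)$ and $w_g$ is $C^\infty$ near $\ell$.
\end{thm}

The relation \eqref{eqn: Poisson} is due to Chazarain~\cite{Ch} and Duistermaat-Guillemin~\cite{DG}, following Colin de Verdi\`ere~\cite{CdV}. It is an equality for generic metrics, and this is how the length spectrum is usually recovered from the eigenvalues. Whether it is always an equality has been asked since that time; see the survey of Zelditch~\cite{Z2}, and Sutton~\cite{Su} for positive results on compact Lie groups.

The closest earlier work known to us is that of Koval-Vig~\cite{KV} on convex planar billiards. For each finite $m$ they construct domains whose wave trace is $C^m$ near a point of the length spectrum. They use orbits of equal length and different Maslov indices and solve for the jets of the boundary, and our cancellations rest on the same principle. We know of no earlier example, for the scalar Laplacian of a closed manifold, in which even one singularity cancels to infinite order.

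The way we reach all lengths up to $T$ comes from contact geometry. To define cylindrical contact homology, Bao-Honda~\cite[Section~2]{BH}, building on Colin-Ghiggini-Honda~\cite{CGH}, remove all elliptic Reeb orbits below a given action. Each unwanted orbit is treated in a thin tube. This creates new unwanted orbits, but only at about twice the action or more, so finitely many rounds suffice. They also choose normal forms in the tubes for which the relevant equation is exactly linear. We apply both devices, with uncancelled singularities in the role of elliptic orbits. Holomorphic curves play no part here.

\begin{rmk}
The $C^0$-norm in Theorem~\ref{main thm} cannot be replaced by the $C^2$-norm. A length carried by a single nondegenerate closed geodesic is singular, and this situation persists under $C^2$-small perturbations.
\end{rmk}

\begin{rmk}
As in \cite{BH}, the construction has no smooth limit as $T\to\infty$. We do not know whether $w_g$ can be smooth on all of $\R\setminus\{0\}$. Our metrics are not real analytic, and we make no claim about isospectral metrics.
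\end{rmk}

\begin{proof}[Outline of proof]
A nondegenerate closed geodesic of Morse index $\sigma$ contributes a positive multiple of $i^{-\sigma}$ to $a_0$. The basic configuration is therefore the following.

\step{The cancellation problem.} Given $\ell$, produce four closed geodesics such that:
\begin{enumerate}
\item[(C1)] each has length exactly $\ell$;
\item[(C2)] their indices represent all the residues modulo $4$;
\item[(C3)] the sizes of their contributions to $a_0$ can be chosen freely among large numbers.
\end{enumerate}
With such geodesics $a_0$ can be given any value. For $k\geq1$, a conformal change vanishing to order $2k+2$ along one of them fixes $a_0,\dots,a_{k-1}$ and moves $a_k$ along the line $i^{k-\sigma}\R$. Two geodesics with indices of opposite parity thus control $a_k$ completely, and a Borel sum controls all the $a_k$ at once. This is done in Section~\ref{section: higher}.

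The main difficulty is to achieve (C1)--(C3) without creating other closed geodesics that would have to be cancelled in turn. In Section~\ref{section: creation} we coil a loop of length $\ell$ inside a small ball and change the metric in a thin tube about it. Up to any fixed length less than $2\ell$, exactly two closed geodesics appear. They have consecutive indices and lengths $\ell$ and $\ell^*$, with $\ell^*$ slightly larger than $\ell$. The hypothesis $d\geq3$ is used to choose the loop so that no geodesic segment is tangent to it twice, and to prescribe the index. Four such tubes solve the cancellation problem at $\ell$ and $\ell^*$ simultaneously.

All the remaining side effects occur near $2\ell$ or beyond. Hence a metric with the required singularities up to time $\Lambda$ can be improved to one with the required singularities up to time $3\Lambda/2$. This induction is carried out in Section~\ref{section: elimination}.
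\end{proof}

\section{Elimination of degenerate geodesics}\label{section: bumpy}

\begin{convention}
Closed geodesics are nonconstant, have unit speed, and are taken up to shift and reversal of the parameter. They may be multiply covered; those that are not are {\em prime}. All metrics are smooth.
\end{convention}

For a closed geodesic $\gamma$, let $P_\gamma$ be the linearized Poincar\'e map and $\sigma(\gamma)$ the Morse index. We call $\gamma$ {\em nondegenerate} if $\det(1-P_\gamma)\neq0$, that is, if it has no nonzero periodic normal Jacobi field. A prime closed geodesic has finitely many multiple points, and two distinct prime closed geodesics meet in finitely many points.

\begin{defn}
A metric is {\em $\Lambda$-bumpy} if its closed geodesics of length $\leq\Lambda$ are nondegenerate.
\end{defn}

\begin{lemma}\label{lemma: stability}
Let $g$ be $\Lambda$-bumpy. It has finitely many closed geodesics of length $\leq\Lambda$, and none with length in $(\Lambda,\Lambda']$ for some $\Lambda'>\Lambda$. Suppose $g'$ is sufficiently $C^2$-close to $g$ and has the same $1$-jet along these geodesics. Then $g'$ is $\Lambda'$-bumpy and has the same closed geodesics of length $\leq\Lambda'$ as $g$.
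\end{lemma}

\begin{proof}
If $g_n\to g$ in $C^2$, the geodesic flows converge in $C^1$ on bounded time intervals. Any sequence of closed $g_n$-geodesics of bounded length has a subsequence converging to a closed $g$-geodesic. By the implicit function theorem, there is exactly one closed $g_n$-geodesic near a nondegenerate closed $g$-geodesic, and it is nondegenerate. Taking $g_n=g$ gives the first assertion. The second follows because the given geodesics are also geodesics of $g'$.
\end{proof}

We need a relative form of the bumpy metric theorem of Abraham~\cite{Ab} and Anosov~\cite{An}. The induction on length in its proof is the classical one.

\begin{lemma}\label{lemma: relative bumpy}
Let $O\subset M$ be open. Suppose that every closed geodesic of $g$ of length $\leq T$ which misses $O$ is nondegenerate. Then there are arbitrarily $C^\infty$-small functions $u\in C_c^\infty(O)$ for which $e^{2u}g$ is $T$-bumpy.
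\end{lemma}

\begin{proof}
Such perturbations preserve the hypothesis, and $g$ is $a$-bumpy for small $a>0$. It therefore suffices to pass from an $a$-bumpy metric, $a<T$, to a $b$-bumpy one, where $b=\min(3a/2,T)$.

\step{Step 1: multiple covers.} On each prime closed geodesic of length $\leq a$ that meets $O$, choose a simple point in $O$ lying on none of the others. Near this point let $u$ be a nonnegative bump function times the squared distance to the geodesic, and put $u=0$ elsewhere. For small $s>0$, the metric $e^{2su}g$ has the same closed geodesics of length $\leq a$, by Lemma~\ref{lemma: stability}.

The index form of any cover of one of the chosen geodesics changes by $s\int\op{Hess}u(X,X)$. This form is positive definite on the kernel of the old index form, since a nonzero Jacobi field has isolated zeros. So for small $s>0$ all the covers of length $\leq T$ are nondegenerate. Rename the new metric $g$. Its degenerate closed geodesics of length $\leq b$ form a compact set $\mathcal D$, and each of them is prime and meets $O$.

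\step{Step 2: prime geodesics.} Let $\gamma\in\mathcal D$. Write the nearby curves as $\exp_\gamma X$, with $X$ a normal field of class $C^2$. Let $\mathcal E(u,X)=0$ be the Euler-Lagrange equation for their length in the metric $e^{2u}g$, where $\mathcal E$ takes values in continuous normal fields. At $(0,0)$ its derivative in $X$ is the Jacobi operator, which is Fredholm of index zero, and its derivative in $u$ is $u\mapsto(\nabla u)^\perp|_\gamma$.

Choose an arc of simple points of $\gamma$ in $O$. Every smooth normal field supported in this arc equals $(\nabla u)^\perp|_\gamma$ for some $u\in C_c^\infty(O)$, and no nonzero Jacobi field is orthogonal to all such fields. Hence $\mathcal E$ is a submersion near $(0,0)$ when $u$ ranges over a suitable finite-dimensional subspace of $C_c^\infty(O)$.

By compactness, one finite-dimensional subspace $V$ serves for finitely many such charts covering $\mathcal D$. In each chart $\mathcal E^{-1}(0)$ is a manifold of dimension $\dim V$. By Sard's theorem, there are arbitrarily small common regular values $u$ of the projections of these manifolds to $V$. For such $u$, the closed geodesics in the charts are nondegenerate. On the other hand, for small $u$ every degenerate closed geodesic of length $\leq b$ is close to $\mathcal D$, and so lies in a chart. Thus $e^{2u}g$ is $b$-bumpy.
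\end{proof}

\section{Wave invariants}\label{section: wave invariants}

This section recalls the two results from microlocal analysis that we use.

\subsection{The trace formula}

Write $\widehat\psi(t)=\int e^{-it\tau}\psi(\tau)\,d\tau$. Let $g$ be $\ell$-bumpy, and let $J\subset(0,\infty)$ be an open interval about $\ell$ containing no other point of $\Lsp(g)$. Choose $\rho$ with $\widehat\rho\in C_c^\infty(J)$ and $\widehat\rho=1$ near $\ell$, and set
$$Z_g(\tau)=\sum_j\rho(\tau-\lambda_j)=\frac1{2\pi}\int e^{it\tau}\,\widehat\rho(t)\,w_g(t)\,dt.$$

\begin{thm}[{Duistermaat-Guillemin \cite[Theorem~4.5 and Section~6]{DG}; see also \cite{Gu,Z1}}]\label{thm: DG}
As $\tau\to+\infty$,
$$Z_g(\tau)\sim e^{i\tau\ell}\sum_{k\geq0}a_k(g,\ell)\,\tau^{-k},\qquad a_k(g,\ell)=\sum_\gamma a_k(\gamma),$$
where $\gamma$ runs over the closed geodesics of length $\ell$. The number $a_k(\gamma)$ depends only on the germ of $g$ along $\gamma$. If $\gamma$ is prime, then
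$$a_0(\gamma)=i^{-\sigma(\gamma)}A(\gamma),\qquad A(\gamma)=\frac{\ell}{\pi\,|\det(1-P_\gamma)|^{1/2}}.$$
\end{thm}

We call $A(\gamma)$ the {\em amplitude} of $\gamma$; it accounts for both orientations. The function $Z_g$ decays rapidly as $\tau\to-\infty$. Hence $w_g$ is smooth near $\ell$ exactly when all the $a_k(g,\ell)$ vanish. For $\ell\notin\Lsp(g)$ they are zero.

\subsection{The local trace}\label{subsection: local trace}

\begin{defn}
A prime nondegenerate closed geodesic $\gamma$ is {\em adjustable} if some point of $\gamma$ is not conjugate to itself along one circuit of $\gamma$. A {\em good arc} is a compact arc $I\subset\gamma$ of such points which contains no multiple point of $\gamma$ and meets no other closed geodesic of the same length.
\end{defn}

Let $I$ be a good arc on a geodesic $\gamma$ of length $\ell$. Take Fermi coordinates $(\theta,y)$ near $I$, with $y\in\R^{d-1}$ and $\gamma=\{y=0\}$. At each point $p$ near $I$ there is a unique geodesic loop close to $\gamma$. Its length $S(p)$ is smooth in $p$, and $S=\ell$ and $dS=0$ on $\gamma$. Let $H(\theta)$ be the Hessian of $S$ in $y$ at $(\theta,0)$. Let $m$ be the index of one circuit of $\gamma$ with fixed endpoints at a point of $I$.

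The periodic normal fields along $\gamma$ split as the direct sum of the fields vanishing at $(\theta,0)$ and the continuous Jacobi fields broken at that point. The summands are orthogonal for the index form, which equals $H(\theta)$ on the second. Therefore $H(\theta)$ is nondegenerate and
\begin{equation}\label{eqn: index}
\sigma(\gamma)=m+\op{ind}H(\theta).
\end{equation}

Let $\varphi_j$ be real orthonormal eigenfunctions. For $f\in C^\infty(M)$ and $\widehat\psi\in C_c^\infty(J)$, put
$$Z[\psi,f](\tau)=\sum_j\psi(\tau-\lambda_j)\int_Mf\varphi_j^2.$$

\begin{fact}\label{fact: local}
Suppose that $\op{supp}f$ meets the closed geodesics of length $\ell$ only in $I$. Then, as $\tau\to+\infty$,
$$Z[\psi,f](\tau)=\int e^{i\tau S(\theta,y)}f(\theta,y)\,b(\theta,y,\tau)\,d\theta\,dy+O(\tau^{-\infty}),$$
where $b$ is a classical symbol of order $(d-1)/2$, supported near $I$. Its leading term on $I$ is
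$$\widehat\psi(\ell)\,e^{-i\pi(d-1)/4}\,i^{-m}\,\beta(\theta)\,\tau^{(d-1)/2},$$
where $\beta$ is a positive smooth function determined by the Jacobi equation along $\gamma$. The expansion is uniform in compact smooth families of metrics and functions satisfying these hypotheses with the same $J$.
\end{fact}

This is the geometric optics form of the wave kernel. Indeed, the kernel of $e^{-it\sqrt\Delta}$ is a Lagrangian distribution associated with the geodesic flow, and only the closed geodesics through $\op{supp}f$ contribute to the singularities of its trace against $f$; see \cite[Section~1]{DG}. Near a geodesic segment with nonconjugate endpoints, the Lagrangian is conormal to $\{t=D(p,p')\}$, where $D$ is the length of the nearby segment from $p$ to $p'$. The kernel is there microlocally $\int_0^\infty e^{i\tau(D-t)}B\,d\tau$, where the symbol $B$ has leading term
$$(2\pi)^{-(d+1)/2}e^{-i\pi(d-1)/4}\,i^{-m}\,|\det Y|^{-1/2}\,\tau^{(d-1)/2}.$$
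Here $Y$ is the final value of the normal Jacobi matrix with initial value $0$ and initial derivative $1$. On the diagonal, the two orientations of $\gamma$ give the same phase $S$ and the same leading term.

\section{Elimination of singularities}\label{section: elimination}

We now prove the two theorems, assuming two propositions whose proofs occupy Sections~\ref{section: creation} and \ref{section: higher}.

\subsection{The two modifications}

\begin{prop}[Creation of closed geodesics]\label{prop: creation}
Let $d\geq3$, let $g$ be $\Lambda$-bumpy, let $O\subset M$ be open and nonempty, and let $\varepsilon,T>0$. For $\nu=1,\dots,n$, let $\ell_\nu\in(\Lambda/2,\Lambda)$ and $j_\nu\in\{0,1,2,3\}$; repetitions are allowed. If $\eta>0$ is sufficiently small, and the numbers $A_\nu,A_\nu^*$ are sufficiently large depending on $\eta$, there is a $\Lambda$-bumpy metric $g'$ such that:
\begin{enumerate}
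\item $\|g'-g\|_{C^0}<\varepsilon$, and the support of $g'-g$ is a compact subset of $O$ missing the closed geodesics of $g$ of length $\leq\Lambda$;
\item the closed geodesics of $g'$ of length $\leq\Lambda$ are those of $g$, together with $2n$ disjoint embedded geodesics $\gamma_\nu,\gamma_\nu^*\subset O$;
\item $\gamma_\nu$ has length $\ell_\nu$, index $j_\nu$ and amplitude $A_\nu$;
\item $\gamma_\nu^*$ has length $\ell_\nu\sqrt{1+\eta}$, index $j_\nu+1$ and amplitude $A_\nu^*$;
\item $\gamma_\nu$ and $\gamma_\nu^*$ are adjustable, and their covers of length $\leq2T$ are nondegenerate.
\end{enumerate}
\end{prop}

\begin{prop}[Adjustment of the higher invariants]\label{prop: higher}
Let $d\geq2$ and let $g$ be $\Lambda$-bumpy. Let $\gamma,\gamma'$ be adjustable closed geodesics of length $\ell\leq\Lambda$ whose indices have opposite parity, and let $c_1,c_2,\ldots\in\C$. There is an arbitrarily $C^2$-small function $u\in C^\infty(M)$, supported in any given neighborhood of $\gamma\cup\gamma'$, such that $g'=e^{2u}g$ satisfies:
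\begin{enumerate}
\item $g'$ and $g$ have the same closed geodesics of length $\leq\Lambda$;
\item they have the same $2$-jet along $\gamma\cup\gamma'$, and the same germ along every other prime closed geodesic of length $\leq\Lambda$;
\item $a_0(g',\ell)=a_0(g,\ell)$, and $a_k(g',\ell)=c_k$ for all $k\geq1$.
\end{enumerate}
\end{prop}

The indices are supplied by the following elementary lemma.

\begin{lemma}\label{lemma: Hill}
Let $\ell>0$ and $j\in\{0,1,2,3\}$. There is a family of smooth functions $k_\mu$ on $\R/\ell\Z$, with $\mu$ in an open interval, such that $-\frac{d^2}{d\theta^2}-k_\mu$ has exactly $j$ negative eigenvalues and no kernel on $\R/\ell\Z$, and no Dirichlet kernel on $[0,\ell]$. Its monodromy $P_\mu$ has the following properties: $|\det(1-P_\mu)|$ takes all sufficiently small positive values, and for all but countably many $\mu$ no eigenvalue of $P_\mu$ is a root of unity.
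\end{lemma}

\begin{proof}
Consider $-\frac{d^2}{d\theta^2}-\epsilon\cos(4\pi\theta/\ell)$ for small $\epsilon>0$. The perturbation splits the double eigenvalue $(2\pi/\ell)^2$, with first order shifts $\pm\epsilon/2$. So the four lowest periodic eigenvalues satisfy $\mu_0<\mu_1<\mu_2<\mu_3$. Take $k_\mu=\mu+\epsilon\cos(4\pi\theta/\ell)$ with $\mu$ slightly less than $\mu_j$. The Dirichlet spectrum is discrete, and $\det(1-P_\mu)\to0$ as $\mu\to\mu_j$. Finally, the union over $N\geq1$ of the spectra on $\R/N\ell\Z$ is countable.
\end{proof}

\subsection{Proof of Theorem~\ref{main thm}}

Lemma~\ref{lemma: relative bumpy}, applied to the whole of $M$, allows us to assume that $g$ is $2T$-bumpy. Let $O$ be a nonempty open set, and shrink it so that it misses the closed geodesics of $g$ of length $\leq T$. Put $c_k(\ell)=0$ for $\ell\notin E$.

For $\Lambda<2T$, call a metric $h$ {\em $\Lambda$-correct} if:
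\begin{itemize}
\item $h$ is $2T$-bumpy and $h-g$ has compact support in $O$;
\item $E\cap(0,\Lambda]\subset\Lsp(h)$;
\item $a_k(h,\ell)=c_k(\ell)$ for all $k\geq0$ and all $\ell\in(0,\Lambda]$.
\end{itemize}
The metric $g$ is $\Lambda$-correct for small $\Lambda>0$. The theorem follows from finitely many applications of the next claim.

\begin{claim}
If $h$ is $\Lambda$-correct and $\Lambda<T$, there are $\frac32\Lambda$-correct metrics arbitrarily $C^0$-close to $h$.
\end{claim}

\begin{proof}
Put $\Lambda_1=\frac74\Lambda$ and $F=(\Lsp(h)\cup E)\cap(\Lambda,\frac32\Lambda]$. This is a finite subset of $(\Lambda_1/2,\Lambda_1)$.

\step{Step 1: leading coefficients.} Apply Proposition~\ref{prop: creation} to $h$ with the bound $\Lambda_1$, taking one label $\nu$ for each pair $(\ell,j)\in F\times\{0,1,2,3\}$. Choose $\eta$ so small that the numbers $\ell^*=\ell\sqrt{1+\eta}$, $\ell\in F$, are less than $\Lambda_1$ and lie outside $\Lsp(h)\cup E$. By Theorem~\ref{thm: DG}, the new metric $h_1$ satisfies
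\begin{align*}
a_0(h_1,\ell)&=a_0(h,\ell)+(A_{\ell,0}-A_{\ell,2})-i(A_{\ell,1}-A_{\ell,3}),\\
a_0(h_1,\ell^*)&=-i(A^*_{\ell,0}-A^*_{\ell,2})-(A^*_{\ell,1}-A^*_{\ell,3}).
\end{align*}
Only differences of amplitudes appear. We can therefore choose the amplitudes as large as the proposition requires, with $a_0(h_1,\ell)=c_0(\ell)$ and $a_0(h_1,\ell^*)=0$.

\step{Step 2: higher coefficients.} At each of the lengths $\ell$ and $\ell^*$ in turn, apply Proposition~\ref{prop: higher} with the bound $\Lambda_1$ to two of the new geodesics with consecutive indices. Keep the supports in $O$. The multiple covers of the new geodesics are longer than $\Lambda_1$, so each application affects the wave invariants at only one length $\leq\Lambda_1$.

Call the resulting metric $h_2$. Its closed geodesics of length $\leq\Lambda$, and its germs along them, are those of $h$. Every point of $\Lsp(h_2)\cup E$ in $(\Lambda,\frac32\Lambda]$ is one of the lengths just treated. Thus $h_2$ is $\frac32\Lambda$-correct, except that it is only known to be $\Lambda_1$-bumpy.

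\step{Step 3: nondegeneracy.} Let $\Gamma$ be the union of the closed geodesics of $h_2$ of length $\leq\Lambda_1$. Consider a closed geodesic of length $\leq2T$ that misses $O\setminus\Gamma$. If it misses $O$, then $h_2=g$ near it, so it is nondegenerate. Otherwise it shares an arc with $\Gamma$, and so covers a prime geodesic in $\Gamma$. If that geodesic comes from $h$, the cover is nondegenerate because $h$ is $2T$-bumpy. If it is new, the cover is nondegenerate by Proposition~\ref{prop: creation}(5), since Step~2 preserved $2$-jets.

We may therefore apply Lemma~\ref{lemma: relative bumpy} to $O\setminus\Gamma$ and obtain a $2T$-bumpy metric close to $h_2$. It equals $h_2$ near $\Gamma$, and by Lemma~\ref{lemma: stability} it has no other closed geodesics of length $\leq\Lambda_1$. Hence it is $\frac32\Lambda$-correct.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: surfaces}}

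For $j=0,1,2,3$, choose a function $k_j$ from Lemma~\ref{lemma: Hill}, in such a way that the four values of $|\det(1-P)|$ agree. Put the metrics
$$(1-k_j(\theta)z^2)\,d\theta^2+dz^2,\qquad\theta\in\R/\ell\Z,\quad |z|\text{ small},$$
on four disjoint annuli in the surface, and extend them to a metric $g$. The core $\gamma_j$ is a closed geodesic of length $\ell$ with Jacobi operator $-\frac{d^2}{d\theta^2}-k_j$. So the cores are adjustable, have indices $0,1,2,3$, and have equal amplitudes. By Lemma~\ref{lemma: relative bumpy} we may make $g$ $\ell$-bumpy without changing it near the cores.

There are finitely many other closed geodesics of length $\ell$. Choose $u\geq0$ vanishing near the cores and not identically zero on any of the others. In the metric $e^{2su}g$, the continuation of each of the others has length $\ell+s\int u+O(s^2)$. So for small $s>0$ this metric is $\ell$-bumpy, and its only closed geodesics of length $\ell$ are the four cores. Their contributions to $a_0$ sum to zero. Now apply Proposition~\ref{prop: higher} to $\gamma_0$ and $\gamma_1$, with all $c_k=0$. \qed

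\section{Creation of closed geodesics}\label{section: creation}

This section proves Proposition~\ref{prop: creation}. The picture to keep in mind is the birth of two closed parallels at an inflection point of the profile of a surface of revolution. For the creation of closed orbits in the Hamiltonian setting, compare \cite{Ci}.

\subsection{Choice of loops}

Shrink $O$ so that it misses the closed geodesics of length $\leq\Lambda$.

\begin{lemma}\label{lemma: loops}
There are disjoint embedded contractible loops $c_1,\dots,c_n\subset O$ such that:
\begin{enumerate}
\item $c_\nu$ has length $\ell_\nu$ and nowhere zero geodesic curvature;
\item no geodesic segment with length in $(0,\Lambda]$ is tangent to $c=\bigcup c_\nu$ at both ends.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the loops successively, in disjoint small coordinate balls. In such a ball, a curve with sufficiently large Euclidean curvature has nonzero geodesic curvature. Take a small round circle, traversed so many times that its length exceeds $\ell_\nu$. Since $d\geq3$, a $C^2$-small perturbation makes it embedded. Shrink it by homotheties until its length is less than $\ell_\nu$. This gives a family $c^r$, $r\in[0,1]$, of embedded loops with nowhere zero curvature, whose lengths at $r=0$ and $r=1$ lie on opposite sides of $\ell_\nu$. These properties persist under small perturbations of the family.

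Let $\mathbb PTM$ be the manifold of tangent lines, of dimension $2d-1$. The pairs of lines tangent to a geodesic segment at its two ends form an immersed submanifold of $\mathbb PTM\times\mathbb PTM$ of dimension $2d$, hence of codimension $2d-2\geq4$. A pair of distinct points on one of the loops $c^r$ depends on three parameters. Similarly, the lines tangent to geodesics that are somewhere tangent to $c_1\cup\dots\cup c_{\nu-1}$ form an immersed surface in $\mathbb PTM$, of codimension $2d-3\geq3$. A point on one of the loops $c^r$ depends on two parameters.

By the multijet transversality theorem \cite[Chapter~II, Theorem~4.13]{GG}, a generic perturbation of the family avoids both submanifolds. Let $c_\nu$ be a member of the perturbed family with length $\ell_\nu$.

This proves (2) for segments with distinct endpoints. Suppose the endpoints coincide. The two velocities cannot be opposite, since the segment would then retrace itself and have zero velocity at its midpoint. So the segment is a closed geodesic of length $\leq\Lambda$ meeting $O$, which we have excluded.
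\end{proof}

We modify the metric near all the $c_\nu$ simultaneously, and drop $\nu$ from the notation when describing one tube. Parametrize the loop by arclength $\theta\in\R/\ell\Z$. Write $\nabla_\theta\dot c=-\kappa e_1$, where $\kappa>0$ and $e_1$ is a unit normal field. The normal bundle is orientable, so $e_1$ extends to a periodic orthonormal normal frame. The exponential map then gives coordinates
$$(\theta,y),\qquad y=(x,z)\in\R\times\R^{d-2},$$
in which $x$ corresponds to $e_1$. Let $G(\theta,y)$ be the coefficient matrix of $g$. Along $y=0$ we have
\begin{equation}\label{eqn: Fermi}
G=d\theta^2+dx^2+|dz|^2,\qquad\partial_xG_{\theta\theta}=2\kappa,\qquad\partial_zG_{\theta\theta}=0.
\end{equation}

\subsection{The model}

Choose $k_\mu$ from Lemma~\ref{lemma: Hill}, with the required index $j$ and with no root of unity among its multipliers. Let $K(\theta)$ be the diagonal matrix of size $d-2$ with entries $k_\mu(\theta),-1,\dots,-1$. For a function $U(x)$, the model metric is
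\begin{equation}\label{eqn: model}
\big(1+U(x)-\langle K(\theta)z,z\rangle\big)\,d\theta^2+dx^2+|dz|^2.
\end{equation}

\begin{lemma}\label{lemma: model}
Suppose $U$ is sufficiently $C^2$-small. Any closed geodesic of \eqref{eqn: model} that is sufficiently $C^1$-close to a circle $\{x=\op{const},\ z=0\}$, traversed once, is itself such a circle and satisfies $U'(x)=0$.
\end{lemma}

\begin{proof}
In terms of arclength $s$, the equation for $z$ is linear:
$$z''+\theta'(s)^2K(\theta(s))\,z=0.$$
The period is close to $\ell$, and $\theta'$ is close to $1$ after a choice of orientation. So the monodromy is close to that of $\ddot z+Kz=0$ based at $\theta(0)$, and does not have $1$ as an eigenvalue. Hence $z=0$.

It follows that $p=(1+U)\theta'$ is constant and that $x''=f(x)$, where $f=\frac12p^2U'(1+U)^{-2}$. The periodic function $v=x'$ has mean zero and satisfies $v''=f'(x)v$. Therefore $\int (v')^2\leq\sup|f'|\int v^2$. Since $f'$ is small, Wirtinger's inequality gives $v=0$. Thus $x$ is constant and $U'(x)=0$.
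\end{proof}

\subsection{Inserting the model}

Let $Q=\{|x|\leq1,\ |z|\leq1\}$. Choose compactly supported smooth functions as follows:
\begin{itemize}
\item $\omega(x)$ equals $x$ for $|x|\leq1$, and $\omega'(x)<1$ for $|x|>1$;
\item $\zeta(z)\in[0,1]$ equals $1$ exactly when $|z|\leq1$;
\item $\chi_0(y)$ equals $1$ near $Q$.
\end{itemize}
Define $\Phi=(\Phi_1,\Phi_2):\R\times\R^{d-2}\to\R\times\R^{d-2}$ by
$$\Phi_1=x-\zeta(z)\omega(x),\qquad\Phi_2=(1-\chi_0(y))\,z.$$
This map vanishes on $Q$ and is the identity outside a compact set. The derivative $\partial_x\Phi_1=1-\zeta\omega'$ is nonnegative and vanishes exactly on $Q$. The support of $\partial_x\Phi_2$ is compact and misses $Q$. Hence, for some $C_0>0$,
\begin{equation}\label{eqn: cone}
|\partial_x\Phi_2|\leq C_0\,\partial_x\Phi_1.
\end{equation}

Let $\chi\in C_c^\infty(\R^{d-1})$ equal $1$ near the closure of $\{y:\Phi(y)\neq y\}$, a set which contains $Q$. For small $\delta>0$, define a metric $g_\delta$ by the coefficient matrix
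$$G_\delta(\theta,y)=G\big(\theta,\delta\Phi(y/\delta)\big)-\chi(y/\delta)\,\langle K(\theta)z,z\rangle\,d\theta^2$$
in each tube, and by $g$ elsewhere. Note that $\Phi$ is substituted into the coefficients; we are not taking a pullback. The metric $g_\delta$ has these properties:
\begin{enumerate}
\item[(G1)] it equals $g$ outside an $O(\delta)$-neighborhood of $c$;
\item[(G2)] $\|g_\delta-g\|_{C^0}=O(\delta)$, and $\|g_\delta\|_{C^1}$ is bounded independently of $\delta$;
\item[(G3)] on $Q_\delta=(\R/\ell\Z)\times\delta Q$ it equals \eqref{eqn: model} with $U=0$.
\end{enumerate}
Since $Q_\delta$ is the closure of its interior, the equality in (G3) holds with all derivatives.

\begin{lemma}\label{lemma: monotone}
There is an open neighborhood $\mathcal U\subset TM$ of the vectors $\pm\dot c(\theta)$, independent of $\delta$, with the following property. For small $\delta$ and all $v\in\mathcal U$ we have $(\partial_xG_\delta)(v,v)\geq0$, and equality can hold only if $v$ is based in $Q_\delta$.
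\end{lemma}

\begin{proof}
We have
$$(\partial_xG_\delta)(v,v)=(\partial_xG)(v,v)\,\partial_x\Phi_1+(\partial_zG)(v,v)\cdot\partial_x\Phi_2-\delta^{-1}(\partial_x\chi)\,\langle Kz,z\rangle\, d\theta(v)^2.$$
The derivatives of $\Phi$ and $\chi$ are taken at $y/\delta$. Those of $G$ are taken at $(\theta,\delta\Phi(y/\delta))$, which is within $O(\delta)$ of $(\theta,y)$.

Let $\kappa_0=\min\kappa$. By \eqref{eqn: Fermi}, if $\mathcal U$ and $\delta$ are small, then $(\partial_xG)(v,v)\geq\kappa_0$ and $|(\partial_zG)(v,v)|\leq\kappa_0/(2C_0)$. By \eqref{eqn: cone}, the first two terms sum to at least $\frac12\kappa_0\,\partial_x\Phi_1$. The last term is $O(\delta)$, and it vanishes except at points where $\partial_x\Phi_1=1$.
\end{proof}

We will combine this with an identity valid for any metric $\widetilde G$ in the tube. A geodesic $\gamma$ satisfies $\frac d{ds}\widetilde G(\gamma',\partial_x)=\frac12(\partial_x\widetilde G)(\gamma',\gamma')$. So if $\gamma$ is closed and stays in the tube,
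\begin{equation}\label{eqn: balance}
\int(\partial_x\widetilde G)(\gamma',\gamma')\,ds=0.
\end{equation}

\begin{lemma}\label{lemma: no extra}
For small $\delta$, every closed geodesic of $g_\delta$ of length $\leq\Lambda$ is either a closed geodesic of $g$ missing $O$, or one of the circles $\{x=x_0,\ z=0\}$, $|x_0|\leq\delta$, in one of the tubes, traversed once.
\end{lemma}

\begin{proof}
Suppose $\gamma_\delta$ is a counterexample for a sequence $\delta\to0$. By (G2), the $\gamma_\delta$ have uniformly bounded acceleration in fixed coordinate charts. Their lengths are thus bounded below, and a subsequence converges in $C^1$ to a closed unit speed curve $\gamma$ of length $\leq\Lambda$. By (G1), $\gamma$ is a $g$-geodesic away from $c$.

Let $B$ be the closed set of times at which $\gamma$ lies on $c$ and is tangent to it. Outside $B$, the curve $\gamma$ meets $c$ only at isolated times. It is $C^1$ there, so it is a $g$-geodesic on the whole complement of $B$. If $B$ were a nonempty proper subset of the parameter circle, a component of its complement would contradict Lemma~\ref{lemma: loops}(2). Two cases remain.

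\step{Case 1: $B$ is empty.} Then $\gamma$ is a closed $g$-geodesic of length $\leq\Lambda$, so it misses $c$. For small $\delta$, the curve $\gamma_\delta$ misses the support of $g_\delta-g$. It is then a closed $g$-geodesic of length $\leq\Lambda$, and so it misses $O$.

\step{Case 2: $B$ is the whole circle.} Then $\gamma$ covers some $c_\nu$, and it does so once because $\Lambda<2\ell_\nu$. For small $\delta$, the velocity of $\gamma_\delta$ stays in $\mathcal U$. By \eqref{eqn: balance} and Lemma~\ref{lemma: monotone}, $\gamma_\delta$ lies in $Q_\delta$. By (G3) it is a geodesic of the model with $U=0$, and Lemma~\ref{lemma: model} shows that it is one of the stated circles.

\medskip
In neither case is $\gamma_\delta$ a counterexample.
\end{proof}

\subsection{Splitting the circles}

Fix a small $\delta$ for which the preceding lemmas hold, $\|g_\delta-g\|_{C^0}<\varepsilon/2$, the modified tubes lie in $O$, and the circles of Lemma~\ref{lemma: no extra} have velocity in $\mathcal U$. Constants may now depend on $\delta$.

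Choose a smooth $\vartheta:\R\to[0,1]$ with $\vartheta(-\delta/2)=0$ and $\vartheta(\delta/2)=1$. Choose also a nonzero smooth $r_0\geq0$ supported in $(-\delta/2,\delta/2)$. Given $\eta>0$, and $b,b^*>0$ sufficiently small relative to $\eta$, define $U$ by
$$U(\delta/2)=0,\qquad U'(x)=\Big(x^2-\frac{\delta^2}4\Big)\Big(\frac{b\,\vartheta(x)+b^*(1-\vartheta(x))}{\delta}+\alpha\,r_0(x)\Big),$$
where $\alpha$ is determined by $U(-\delta/2)=\eta$. Then $0<\alpha=O(\eta)$, and $U=O(\eta)$ in $C^2$ on bounded sets, uniformly in $b$ and $b^*$. The only critical points of $U$ are $\pm\delta/2$, and
$$U''(\delta/2)=b,\qquad U''(-\delta/2)=-b^*,\qquad U'(x)>0\ \text{ for }|x|>\delta/2.$$

Let $g'$ be given in each tube by
$$G'=G_\delta+\chi(y/\delta)\,U(x)\,d\theta^2,$$
and by $g$ elsewhere. We use the same $\eta$ in all the tubes, while $b$ and $b^*$ may depend on the tube. On $Q_\delta$ this metric is the model \eqref{eqn: model}. The circles
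$$\gamma=\{x=\delta/2,\ z=0\},\qquad\gamma^*=\{x=-\delta/2,\ z=0\}$$
are therefore closed geodesics, of lengths $\ell$ and $\ell\sqrt{1+\eta}$.

\begin{proof}[Proof of Proposition~\ref{prop: creation}]
Statement (1) holds for small $\eta$.

Suppose (2) fails for a sequence $\eta\to0$ and some choices of $b,b^*$. Since $g'\to g_\delta$ in $C^2$, the additional geodesics subconverge to one of those listed in Lemma~\ref{lemma: no extra}. If the limit misses $O$, they are eventually closed $g$-geodesics, a contradiction. Suppose the limit is a circle with $|x_0|=\delta$. Near it $\chi(y/\delta)=1$ and $U'>0$, so $(\partial_xG')(v,v)>0$ for the nearby vectors $v\in\mathcal U$, by Lemma~\ref{lemma: monotone}. This contradicts \eqref{eqn: balance}. Finally, suppose $|x_0|<\delta$. The additional geodesics then eventually lie in $Q_\delta$, and by Lemma~\ref{lemma: model} they are $\gamma$ or $\gamma^*$. This proves (2).

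With $\theta$ as the parameter, the normal Jacobi equations along $\gamma$ and $\gamma^*$ are
$$\ddot\xi=\tfrac12U''(\pm\delta/2)\,\xi,\qquad\ddot z=-K(\theta)z.$$
The index form is a positive multiple of
$$\int\big(\dot\xi^2+\tfrac12U''\xi^2+|\dot z|^2-\langle Kz,z\rangle\big)\,d\theta.$$
By the choice of $K$, the $z$-part has index $j$, is nondegenerate on every cover, and has no Dirichlet kernel on $[0,\ell]$. For small $b^*$, the $\xi$-part has index $0$ on $\gamma$ and index $1$ on $\gamma^*$. It also has no Dirichlet kernel on $[0,\ell]$, and is nondegenerate on the simple geodesics and on their covers of length $\leq2T$. This gives the indices and (5), and shows that $g'$ is $\Lambda$-bumpy.

Finally, there is a constant $D>0$, depending only on $K$, such that
\begin{align*}
|\det(1-P_\gamma)|&=D\,\big(2\cosh(\ell\sqrt{b/2})-2\big),\\
|\det(1-P_{\gamma^*})|&=D\,\big(2-2\cos(\ell\sqrt{b^*/2})\big).
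\end{align*}
As $b$ and $b^*$ range over small positive numbers, the two amplitudes independently take all sufficiently large values. This completes (3) and (4).
\end{proof}

\section{The higher wave invariants}\label{section: higher}

It remains to prove Proposition~\ref{prop: higher}. That the highest jet enters a wave invariant linearly is familiar from the work of Guillemin~\cite{Gu} and Zelditch~\cite{Z1}. We derive the form we need from the first variation of the eigenvalues.

\subsection{Variation of the coefficients}

We use the notation of Section~\ref{subsection: local trace}, and write $\mathcal L_\theta=\langle H(\theta)^{-1}\partial_y,\partial_y\rangle$.

\begin{lemma}\label{lemma: variation}
Let $I$ be a good arc on a geodesic $\gamma$ of length $\ell$, and let $k\geq1$. Let $u\in C^\infty(M)$ satisfy $u=O(|y|^{2k+2})$ near $I$, and suppose that its support meets the closed geodesics of length $\ell$ only in $I$. Assume that the metrics $g_s=e^{2su}g$, $s\in[0,1]$, are $\ell$-bumpy and have the same closed geodesics with length in $J$. Then $a_j(g_1,\ell)=a_j(g,\ell)$ for $j<k$, and
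\begin{equation}\label{eqn: variation}
a_k(g_1,\ell)-a_k(g,\ell)=i^{\,k-\sigma(\gamma)}\int_I\beta_k(\theta)\,(\mathcal L_\theta^{k+1}u)(\theta,0)\,d\theta.
\end{equation}
Here $\beta_k$ is a continuous, real, nowhere zero function depending only on $k$ and the $2$-jet of $g$ along $\gamma$.
\end{lemma}

\begin{proof}
We compute at a given $s$, using the metric $g_s$ throughout. With $\Delta\geq0$,
$$\partial_s\Delta=-2u\Delta-(d-2)\langle\nabla u,\nabla\,\cdot\,\rangle.$$
By analytic perturbation theory \cite[Chapter~VII]{Ka}, the eigenvalues and eigenfunctions can be labelled analytically in $s$. The zero eigenvalue is constant. For the others, integration by parts gives
$$\partial_s\lambda_j=-\lambda_j\int u\varphi_j^2-\frac{d-2}{4\lambda_j}\int(\Delta u)\varphi_j^2.$$
The positive eigenvalues are bounded below uniformly in $s$. Weyl's law therefore justifies termwise differentiation:
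$$\partial_sZ_{g_s}(\tau)=\sum_{\lambda_j>0}\rho'(\tau-\lambda_j)\Big(\lambda_j\int u\varphi_j^2+\frac{d-2}{4\lambda_j}\int(\Delta u)\varphi_j^2\Big).$$

Put $\psi_n(r)=r^n\rho'(r)$. Then $\widehat\psi_n\in C_c^\infty(J)$ and $\widehat\psi_0(\ell)=i\ell$. Substitute
$$\lambda_j=\tau-(\tau-\lambda_j),\qquad\frac1{\lambda_j}=\sum_{n<N}\frac{(\tau-\lambda_j)^n}{\tau^{n+1}}+\frac{(\tau-\lambda_j)^N}{\tau^N\lambda_j}.$$
Estimating the remainder by Weyl's law, we obtain
\begin{equation}\label{eqn: derivative}
\partial_sZ_{g_s}=\tau Z[\psi_0,u]-Z[\psi_1,u]+\frac{d-2}4\sum_{n<N}\tau^{-n-1}Z[\psi_n,\Delta u]+O(\tau^{d-N}).
\end{equation}

Suppose $f=O(|y|^{2q})$ near $I$ and $\op{supp}f\subset\op{supp}u$. Apply stationary phase in $y$ \cite[Theorem~7.7.5]{Ho} to the integral in Fact~\ref{fact: local}. The terms of order less than $q$ in that expansion vanish. In the term of order $q$, all $2q$ derivatives must fall on $f$. The phase is
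$$e^{-i\pi(d-1)/4}\,i^{-m}\,e^{i\pi\op{sgn}H/4}=i^{-\sigma(\gamma)},$$
by \eqref{eqn: index}. Hence
\begin{equation}\label{eqn: stationary}
Z[\psi,f]=e^{i\tau\ell}\,\widehat\psi(\ell)\,\frac{i^{\,q-\sigma(\gamma)}}{q!\,(2\tau)^q}\int_I\widetilde\beta(\theta)\,(\mathcal L_\theta^qf)(\theta,0)\,d\theta+O(\tau^{-q-1}),
\end{equation}
where $\widetilde\beta=(2\pi)^{(d-1)/2}\beta\,|\det H|^{-1/2}>0$. The $2$-jet of $g_s$ along $\gamma$ does not depend on $s$, so neither do $H$ and $\widetilde\beta$.

We use \eqref{eqn: stationary} with $q=k+1$ for $f=u$, and with $q=k$ for $f=\Delta u$. For $N$ large, every term on the right of \eqref{eqn: derivative} except the first is $O(\tau^{-k-1})$. The first term is $e^{i\tau\ell}\tau^{-k}$ times the right side of \eqref{eqn: variation}, up to $O(\tau^{-k-1})$, with
$$\beta_k=-\frac{\ell\,\widetilde\beta}{2^{k+1}(k+1)!}.$$
The estimates are uniform in $s$. Integrating over $[0,1]$ and comparing with Theorem~\ref{thm: DG} proves the lemma.
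\end{proof}

\subsection{Proof of Proposition~\ref{prop: higher}}

Choose good arcs $I\subset\gamma$ and $I'\subset\gamma'$. We may assume that each meets no other prime closed geodesic of length $\leq\Lambda$. Take disjoint small neighborhoods of the two arcs with the same property, inside the given neighborhood of $\gamma\cup\gamma'$. All our functions will be supported in fixed compact subsets of these neighborhoods.

By Lemma~\ref{lemma: stability}, there is $\epsilon>0$ with the following property. If such a function $v$ has $\|v\|_{C^2}\leq\epsilon$ and vanishing $2$-jet along $\gamma\cup\gamma'$, then $e^{2v}g$ satisfies (1) and (2) and has no lengths in a fixed interval $(\Lambda,\Lambda']$. In particular, Lemma~\ref{lemma: variation} applies along any segment in this convex set of functions, with a single interval $J$. We may take $\epsilon$ as small as we like.

Since $H$ is nondegenerate, after shortening $I$ there is a linear function $l(y)$ such that $\langle H(\theta)^{-1}l,l\rangle\neq0$ on $I$. Fix a nonzero bump function $\chi_1(\theta)\geq0$ supported in $I$, and a cutoff $\chi_2(y)$ equal to $1$ near $0$. For small $r>0$, put
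$$v_{k,r}=\chi_1(\theta)\,l(y)^{2k+2}\,\chi_2(y/r).$$
Then $\|v_{k,r}\|_{C^{2k+1}}\to0$ as $r\to0$. On the other hand,
$$(\mathcal L_\theta^{k+1}v_{k,r})(\theta,0)=(2k+2)!\,\chi_1(\theta)\,\langle H(\theta)^{-1}l,l\rangle^{k+1}$$
does not depend on $r$, and it has constant sign where it is nonzero. Thus the right side of \eqref{eqn: variation} for $v_{k,r}$ is a nonzero number $e_k\in i^{\,k-\sigma(\gamma)}\R$, independent of $r$. Define $v'_{k,r}$ and $e_k'$ in the same way using $\gamma'$. The indices have opposite parity, so $e_k$ and $e_k'$ form a real basis of $\C$.

We now choose $u_1,u_2,\dots$ inductively, and write $g^{(k)}=e^{2(u_1+\dots+u_k)}g$ and $g^{(0)}=g$. Given $g^{(k-1)}$, let $s_k,s_k'\in\R$ solve
$$s_ke_k+s_k'e_k'=c_k-a_k(g^{(k-1)},\ell).$$
Put $u_k=s_kv_{k,r}+s_k'v'_{k,r}$, with $r$ so small that each summand has $C^{2k+1}$-norm at most $2^{-k-1}\epsilon$. Apply Lemma~\ref{lemma: variation} to each summand in turn. It shows that $a_k(g^{(k)},\ell)=c_k$ and that the lower invariants are unchanged.

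The series $u=\sum_ku_k$ converges in $C^\infty$, and $\|u\|_{C^2}\leq\epsilon$. So $g'=e^{2u}g$ satisfies (1) and (2), which imply that $a_0$ is unchanged. For each $k\geq1$, the tail $\sum_{j>k}u_j$ is $O(|y|^{2k+4})$ near both arcs. Apply Lemma~\ref{lemma: variation} to its two parts, with $k+1$ in place of $k$. This gives
$$a_k(g',\ell)=a_k(g^{(k)},\ell)=c_k.$$
This proves Proposition~\ref{prop: higher}, and with it Theorems~\ref{main thm} and \ref{thm: surfaces}. \qed

\begin{thebibliography}{CGH}

\bibitem[Ab]{Ab} R.\ Abraham, {\em Bumpy metrics}, Global Analysis, Proc.\ Sympos.\ Pure Math.\ 14, Amer.\ Math.\ Soc., 1970, 1--3.

\bibitem[An]{An} D.\ V.\ Anosov, {\em On generic properties of closed geodesics}, Math.\ USSR-Izv.\ 21 (1983), 1--29.

\bibitem[BH]{BH} E.\ Bao and K.\ Honda, {\em Definition of cylindrical contact homology in dimension three}, J.\ Topol.\ 11 (2018); arXiv:1412.0276.

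\bibitem[Ch]{Ch} J.\ Chazarain, {\em Formule de Poisson pour les vari\'et\'es riemanniennes}, Invent.\ Math.\ 24 (1974), 65--82.

\bibitem[Ci]{Ci} K.\ Cieliebak, {\em Symplectic boundaries: creating and destroying closed characteristics}, Geom.\ Funct.\ Anal.\ 7 (1997), 269--321.

\bibitem[CGH]{CGH} V.\ Colin, P.\ Ghiggini and K.\ Honda, {\em The equivalence of Heegaard Floer homology and embedded contact homology via open book decompositions I}, arXiv:1208.1074.

\bibitem[CdV]{CdV} Y.\ Colin de Verdi\`ere, {\em Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques II}, Compositio Math.\ 27 (1973), 159--184.

\bibitem[DG]{DG} J.\ J.\ Duistermaat and V.\ Guillemin, {\em The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent.\ Math.\ 29 (1975), 39--79.

\bibitem[GG]{GG} M.\ Golubitsky and V.\ Guillemin, {\em Stable mappings and their singularities}, Springer, 1973.

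\bibitem[Gu]{Gu} V.\ Guillemin, {\em Wave-trace invariants}, Duke Math.\ J.\ 83 (1996), 287--352.

\bibitem[Ho]{Ho} L.\ H\"ormander, {\em The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[Ka]{Ka} T.\ Kato, {\em Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[KV]{KV} I.\ Koval and A.\ Vig, {\em Silent orbits and cancellations in the wave trace}, preprint, 2024.

\bibitem[Su]{Su} C.\ Sutton, {\em On the Poisson relation for compact Lie groups}, Ann.\ Global Anal.\ Geom.\ 57 (2020).

\bibitem[Z1]{Z1} S.\ Zelditch, {\em Wave invariants for non-degenerate closed geodesics}, Geom.\ Funct.\ Anal.\ 8 (1998), 179--217.

\bibitem[Z2]{Z2} S.\ Zelditch, {\em The inverse spectral problem}, Surveys in Differential Geometry IX, International Press, 2004, 401--467.

\end{thebibliography}

\end{document}
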